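\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Extension sets in the polydisk]{Fundamental operators and norm-preserving extension from subvarieties of the polydisk}
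\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Agler and McCarthy says that a subset of the bidisk from which holomorphic functions extend without increase of norm is, under a natural convexity hypothesis, a holomorphic retract. We determine all such subsets of the polydisk $\bD^n$, for every $n$ and with no assumption of algebraicity.
(i) We attach to each convex polygon a surface in a polydisk which is not a retract, and we use a fundamental operator and a Douglas-type functional model to show that it has the norm-preserving extension property.
(ii) We show that every convex extension set, in the sense defined below, is either a retract or a graph over one of these surfaces.
(iii) We conclude that, up to automorphism, the only non-retract in the tridisk is the surface $z_1+z_2+z_3=z_1z_2+z_2z_3+z_3z_1$.
\end{abstract}

\maketitle

\section{Introduction}

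Let $V$ be a nonempty subset of the polydisk $\bD^n$, and write $\|f\|_V=\sup_V|f|$. Let $\cA$ be either the polydisk algebra $A(\bD^n)$ or $H^\infty(\bD^n)$. We say that $V$ has the {\em $\cA$-extension property} if for each $f\in\cA$ there is $F\in H^\infty(\bD^n)$ with
\begin{equation}\label{EP}
F|_V=f|_V \quad\text{and}\quad \|F\|_{\bD^n}=\|f\|_V .
\end{equation}
Any dense subset of $\bD^n$ has this property, so one also asks that $V$ be {\em $\cA$-convex}: for each $\mu\in\bD^n\setminus V$ there is $f\in\cA$ with $|f(\mu)|>\|f\|_V$. We call $V$ an \textbf{extension set} if both conditions hold for at least one of the two choices of $\cA$. The choice $\cA=H^\infty(\bD^n)$ covers common zero sets of bounded holomorphic functions. By a normal families argument, the choice $\cA=A(\bD^n)$ covers the relatively polynomially convex sets with the polynomial extension property studied in \cite{AM03,KM20}.

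The obvious examples are the {\em retracts}, i.e., the ranges of holomorphic maps $r\colon\bD^n\to\bD^n$ with $r\circ r=r$: one takes $F=f\circ r$. By a theorem of Heath and Suffridge \cite{HS}, these are, up to a permutation of coordinates, the graphs of holomorphic maps $\bD^d\to\bD^{n-d}$. The problem of describing all extension sets goes back to Rudin \cite[Chapter 7]{Rudin}. Agler and McCarthy \cite{AM03} proved that in $\bD^2$ there are only retracts. In the symmetrized bidisk, Agler, Lykova and Young \cite{ALY} found further examples, which are reducible curves.

For $n\ge3$ the results known to us are partial. Guo, Huang and Wang \cite{GHW} treated sets with a linear norm-preserving extension operator. Kosi\'nski and McCarthy \cite{KM20} showed that one-dimensional algebraic extension sets in $\bD^3$ are retracts and found restrictions on two-dimensional ones, and Maciaszek \cite{Mac} extended the first result to $\bD^n$. Kosi\'nski and Zwonek \cite{KZ} studied the surface
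\begin{equation}\label{K}
\cK=\{z\in\bD^3\colon z_1+z_2+z_3=z_1z_2+z_2z_3+z_3z_1\},
\end{equation}
which is not a retract although its Carath\'eodory distance agrees with that of the tridisk, as it must for an extension set. The closest result to ours is that of Kosi\'nski and McCarthy \cite{KM25}: up to isomorphism, $\cK$ is the only algebraic non-retract in $\bD^3$ with this metric property. This leaves open whether $\cK$ is an extension set, what happens for non-algebraic sets, and what happens for $n>3$.

In this paper we answer these questions. For $a\in\bC$ put
\begin{equation}\label{Phi}
\Phi_a(s,p)=\frac{p+\overline a s}{1+as}.
\end{equation}
Given $a_1,\dots,a_m\in\bC$ whose convex hull has $0$ in its interior, the points $(\Phi_{a_1}(s,p),\dots,\Phi_{a_m}(s,p))$ which lie in $\bD^m$ form what we call a \textbf{polygonal surface}. Our main result (Theorem \ref{T:main}) is that {\em a subset of $\bD^n$ is an extension set if and only if it is a retract or, up to an automorphism of $\bD^n$, the graph of a holomorphic map from a polygonal surface in $\bD^m$ into $\bD^{n-m}$.} A triangle gives $\cK$. Thus the theorem of Agler and McCarthy fails in every polydisk of dimension at least three, but it fails only for surfaces.

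The extension theorem comes from the method used by Ball and Sau \cite{BS} for tetrablock contractions. One fixes the Douglas model \cite{Douglas} of a single coordinate, and the remaining coordinates lift to linear pencils whose coefficients, the {\em fundamental operators}, act on its defect space. Fundamental operators originate in \cite{BPSR}, and their pencils were used to prove von Neumann inequalities on the symmetrized bidisk by Pal and Shalit \cite{PS}. In \cite{BS} there are two pencils, which need not commute. On a polygonal surface there is only one, and the contractivity of $m$ commuting matrices becomes the single condition that the numerical range of the fundamental operator lies in a polygon. We make no claim of priority for the surfaces themselves. For $|a|=1/2$ the functions \eqref{Phi} are, up to rotations, those of Agler and Young \cite{AY}, and a disk in place of the polygon gives the symmetrized bidisk.

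For the converse we begin with the balanced-pair argument of Agler, McCarthy and Thomas \cite{AM03}. We then combine a rigidity property of rational curves in surfaces with an interpolation problem of degree two, in the spirit of \cite{Kos}.

The paper has four further sections. Section \ref{S:fund} shows that extension sets are connected manifolds containing many geodesics. Section \ref{S:model} constructs the functional model and proves the extension theorem. Section \ref{S:rulings} shows that a non-retract has dimension two and projects into a polygonal surface, and Section \ref{S:class} completes the classification.

\section{The fundamentals of extension sets}\label{S:fund}

In this section $V\subset\bD^n$ is an extension set.

\subsection{Notation}
If $\mu\notin V$, choose $f\in\cA$ with $|f(\mu)|>\|f\|_V$ and $F$ as in \eqref{EP}. Then $F-f$ vanishes on $V$ and not at $\mu$. Hence $V$ is a closed analytic subset of $\bD^n$. Automorphisms of $\bD^n$ carry extension sets to extension sets, and we use them freely to normalize.

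For a tangent vector $\xi$ at $\lambda\in\bD^n$ we write
$$
\xi_j=\frac{dz_j(\xi)}{1-|\lambda_j|^2},\qquad \|\xi\|=\max_j|\xi_j|,
$$
and we call the index $j$ \textbf{active} if $|\xi_j|=\|\xi\|$. For points, $\|z\|=\max_j|z_j|$. A unit vector in a linear space $T$ of tangent vectors is \textbf{full} if its active coordinates separate the points of $T$. For a set $J$ of indices we put $z_J=(z_j)_{j\in J}$ and
$$
V_J=\{z\in V\colon z_j=z_k\text{ for all } j,k\in J\}.
$$

\subsection{Two lemmas}

\begin{lemma}\label{L:isolated}
Suppose that $0\in V$, and let $x$ be either a nonzero point of $V$ or a nonzero vector in the Zariski tangent space of $V$ at $0$. Suppose that the numbers $x_j$, $j\in J\neq\emptyset$, are equal and have modulus $\|x\|$. Then $x$ in the first case, and $0$ in the second, is not an isolated point of $V_J$.
\end{lemma}

\begin{proof}
Call the point in question $y$, and rotate so that $x_j=\|x\|$ for $j\in J$. Let $\fM$ be the maximal ideal space of the uniform closure of $\cA|_V$. For $\mu\in\bD^n$, each $f\in\cA$ can be written $f(\mu)+\sum(z_j-\mu_j)g_j$ with $g_j\in\cA$. With $\cA$-convexity, this shows that the open subset of $\fM$ lying over $\bD^n$ is $V$.

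For $f\in\cA$ with $f(0)=0$, put $\ell(f)=f(x)/\|x\|$ in the first case and $\ell(f)=df(x)/\|x\|$ in the second. The Schwarz lemma, applied to the extension \eqref{EP}, gives $|\ell(f)|\le\|f\|_V$. So $\ell$ is represented by a measure on $\fM$ of norm at most one. Since $\ell(z_j)=1$ for $j\in J$, this measure is carried by the part of
$$
X=\{\chi\in\fM\colon\chi(z_j)=\chi(z_k)\text{ for } j,k\in J\}
$$
where these coordinates are unimodular.

Now $X$ is the maximal ideal space of a quotient algebra. If $y$ were isolated in $V_J$, it would be isolated in $X$. The \v Silov idempotent theorem would then give $e\in\cA$ with $|e(y)|>2/3$ and $|e|<1/3$ on $X\setminus\{y\}$. This contradicts $\ell(ez_j)=e(y)$.
\end{proof}

\begin{lemma}\label{L:max}
Let $W$ be a connected closed complex submanifold of $\bD^n$ of positive dimension which meets $r\bD^n$, where $r<1$. Let $g\not\equiv0$ be holomorphic on $W$. Then there is $\lambda\in W$ with $\|\lambda\|=r$ and $g(\lambda)\ne0$ at which $z_J|_W$ is an immersion, where $J=\{j\colon|\lambda_j|=r\}$.

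In particular, a nonzero homogeneous polynomial on a nonzero space $T$ of tangent vectors cannot vanish at every full vector.
\end{lemma}

\begin{proof}
After multiplying $g$ by another nonzero holomorphic function, we may assume that $g$ vanishes wherever some $z_I|_W$ has less than its maximal rank. Among the points where $|g|$ attains its maximum over $W\cap r\overline\bD{}^n$, choose $\lambda$ with $J$ as large as possible.

If $z_J$ is not an immersion at $\lambda$, then its fiber has an irreducible component $Z$ of positive dimension through $\lambda$. Since $|g|$ has a local maximum on $Z$ at $\lambda$, the function $g$ is constant on $Z$. As $Z$ is connected and not compact, the set $\{z\in Z\colon|z_k|<r\text{ for }k\notin J\}$ has a boundary point in $Z$. This is a maximum point with a larger $J$, a contradiction. For the last assertion take $W=T\cap\bD^n$.
\end{proof}

\subsection{Smoothness and geodesics}

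\begin{thm}\label{T:smooth}
Let $V$ be an extension set. Then:
\begin{enumerate}
\item $V$ is a connected complex submanifold of $\bD^n$, say of dimension $d$.
\item For each unit vector $\xi\in T_\lambda V$ there is a holomorphic map $\gamma\colon\bD\to V$ with $\gamma(0)=\lambda$ such that, for each active $j$, the component $\gamma_j$ is an automorphism of $\bD$ with $\gamma_j'(0)=dz_j(\xi)$.
\item If there are a point $\lambda\in V$ and a set $B$ of $d$ indices with $\|\xi\|=\max_{j\in B}|\xi_j|$ on $T_\lambda V$, then $V$ is a retract.
\end{enumerate}
\end{thm}

We call the map in (2) a \textbf{geodesic} for $\xi$. If $\xi$ is full, then $\gamma'(0)=\xi$.

\begin{proof}
We may assume that $V$ has more than one point. By Lemma \ref{L:isolated} it then has no isolated points.

We first prove smoothness at a given point, which we move to $0$. Let $T$ be the Zariski tangent space there. Near $0$, the set $V$ lies in a manifold $M$ with tangent space $T$. Let $\xi\in T$ be full with active set $J$, and rotate so that $\xi_j=1$ for $j\in J$. Then $z_J$ embeds the germ of $V_J$ in the diagonal disk. By Lemma \ref{L:isolated}, this germ is a smooth curve tangent to $\xi$. Therefore, if a holomorphic germ on $M$ vanishes on $V$, its lowest homogeneous term vanishes at every full vector. By Lemma \ref{L:max} the germ is zero. Thus $V=M$ near $0$.

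Next we establish the following claim. {\em Suppose that $0\in V$, that $\lambda\in V_J\setminus\{0\}$ has $|\lambda_j|=\|\lambda\|$ for $j\in J$, and that $z_J|_V$ is an immersion at $\lambda$. Then the irreducible component $\Gamma$ of $V_J$ through $\lambda$ is a curve on which $\|z\|=|\tau|$, where $\tau$ is the common value of the $z_j$, $j\in J$. In particular $\tau\colon\Gamma\to\bD$ is proper and onto, and $0\in\Gamma$.}

Indeed, $V_J$ is a smooth curve near $\lambda$ by Lemma \ref{L:isolated}. Let $\Gamma^*$ consist of the nonzero points of $\Gamma$ at which $z_J|_V$ is an immersion. Its complement in $\Gamma$ is discrete, so it is connected, and $V_J=\Gamma$ near each of its points. Suppose that $\|\mu\|=|\tau(\mu)|$ at $\mu\in\Gamma^*$, and that $\mu_k=\omega\tau(\mu)$ with $|\omega|=1$. By Lemma \ref{L:isolated}, $\mu$ is not an isolated zero of $z_k-\omega\tau$ on $\Gamma$, so $z_k=\omega\tau$ on $\Gamma$. Hence the set where $\|z\|=|\tau|$ is open as well as closed in $\Gamma^*$, and the claim follows.

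If $V$ were disconnected, we could assume that $0\in V$ lies outside a component $W$. Lemma \ref{L:max} gives a point $\lambda\in W$ to which, after a rotation of the coordinates, the claim applies. Then $\Gamma$ joins $\lambda$ to $0$, a contradiction. This proves (1).

For (2), take $\lambda=0$. If $\xi$ is not full, move it in a direction annihilated by its active coordinates until a new index becomes active. Repeating this, we may assume that $\xi$ is full, with $\xi_j=1$ on its active set $J$. The claim applies to the nonzero points of $V_J$ near $0$. The proper map $\tau\colon\Gamma\to\bD$ has just one zero, which is simple, so it has degree one. Its inverse is $\gamma$.

For (3), take $\lambda=0$ and write $V$ near $0$ as the graph of a map $f$ of the variables $z_B$. By (2), for each $\zeta\in\bT^B$ the map $t\mapsto f(t\zeta)$ extends to a map $\bD\to\bD^{n-d}$. The homogeneous terms of $f$ are thus bounded by one on $\bT^B$, so $f$ extends to $\bD^B$. By the maximum principle its values lie in $\bD^{n-d}$. Its graph is a connected closed submanifold which agrees with $V$ near $0$, and so equals $V$.
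\end{proof}

\section{A functional model for polygonal surfaces}\label{S:model}

In this section we fix $a=(a_1,\dots,a_m)\in\bC^m$ such that $0$ is an interior point of the convex hull of the $a_j$.

\subsection{Polygonal surfaces}
Define the bounded open polygon $K_a$ and the domain $\Omega_a$ by
\begin{align*}
K_a&=\{\beta\in\bC\colon1+2\re(a_j\beta)>0\text{ for all }j\},\\
\Omega_a&=\{(\beta+\overline\beta p,\,p)\colon\beta\in K_a,\ p\in\bD\}.
\end{align*}
For $|p|<1$, the equation $s=\beta+\overline\beta p$ has the unique solution $\beta=(s-\overline sp)/(1-|p|^2)$. Thus $\Omega_a$ is homeomorphic to $K_a\times\bD$. We refer to the disks on which $\beta$ is constant as \textbf{lines}. A computation gives
\begin{equation}\label{basic}
\begin{aligned}
|1+a_js|^2-|p+\overline{a_j}s|^2&=1-|p|^2+2\re\big(a_j(s-\overline sp)\big)\\
&=(1-|p|^2)\big(1+2\re(a_j\beta)\big).
\end{aligned}
\end{equation}
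So $\Phi=(\Phi_{a_1},\dots,\Phi_{a_m})$ maps $\Omega_a$ into $\bD^m$, and each $\Phi_{a_j}$ is an automorphism of $\bD$ on each line. We put $Y_a=\Phi(\Omega_a)$.

\begin{proposition}\label{P:embed}
The map $\Phi$ is a biholomorphism of $\Omega_a$ onto the closed submanifold $Y_a$ of $\bD^m$, and
\begin{equation}\label{det}
Y_a=\big\{z\in\bD^m\colon\operatorname{rank}\,[\,z_j,\ 1,\ a_jz_j-\overline{a_j}\,]_{j=1}^m\le2\big\}.
\end{equation}
\end{proposition}

\begin{proof}
The rank condition says that the equations $z_j(x_0+a_jx_1)=x_2+\overline{a_j}x_1$ have a nonzero solution. This holds on $Y_a$. Conversely, given such a solution and $z\in\bD^m$, the numbers $\delta_j=|x_0+a_jx_1|^2-|x_2+\overline{a_j}x_1|^2$ are nonnegative. Each vanishes only if both of its terms do, so they are not all zero. Averaging with positive weights for which the $a_j$ have mean zero gives $|x_0|>|x_2|$.

Write the solution as $(1,s,p)$. If $\delta_j=0$, then $|p|=|a_js|=1$, which is false. So $(s,p)\in\Omega_a$ by \eqref{basic}, and $z=\Phi(s,p)$. Since every nonzero solution has $x_0\neq0$, the last two columns in \eqref{det} are independent. Cramer's rule then recovers $(s,p)$ holomorphically from $z$.
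\end{proof}

\begin{remark}\label{R:normalize}
The local change of coordinates $(s,p)\mapsto(s/(1+bs),\Phi_b(s,p))$ replaces each $a_j$ by $a_j-b$. A real dilation of $s$ dilates the $a_j$. Finally, for $|\omega|=1$ we have $\Phi_{\omega a_j}(\overline\omega s,\overline\omega^2p)=\overline\omega^2\Phi_{a_j}(s,p)$.
\end{remark}

\subsection{The fundamental operator}
The next result is the polygonal counterpart of the existence theorem for fundamental operators in \cite{BPSR,BS}.

\begin{proposition}\label{P:fund}
Let $S,P$ be commuting operators on a finite-dimensional Hilbert space $\cH$, with joint spectrum in $\Omega_a$. Suppose that $\|\Phi_{a_j}(S,P)\|\le1$ for all $j$. Then $P$ is a contraction. With $D=(I-PP^*)^{1/2}$, there is an operator $G$ on $\cD=\operatorname{Ran}D$, with numerical range in $\overline{K_a}$, such that
\begin{equation}\label{fund}
S-PS^*=DGD\quad\text{and}\quad DS^*=G^*D+GDP^*.
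\end{equation}
\end{proposition}

\begin{proof}
The hypothesis gives $(I+a_jS)(I+a_jS)^*\succeq(P+\overline{a_j}S)(P+\overline{a_j}S)^*$. The terms in $SS^*$ cancel, leaving
\begin{equation}\label{linear}
I-PP^*+2\re\big(a_j(S-PS^*)\big)\succeq0 .
\end{equation}
This inequality persists when $a_j$ is replaced by any point of the convex hull, and hence by any point near $0$. Therefore $P$ is a contraction and $|\langle(S-PS^*)x,x\rangle|\le C\|Dx\|^2$ for some $C$. Polarization gives $G$ satisfying the first equation. Now \eqref{linear} reads $I+2\re(a_jG)\succeq0$, which is the assertion about the numerical range.

Both sides of the second equation have range in $\cD$. After multiplication on the left by $D$, both become $S^*-PP^*S^*$.
\end{proof}

\subsection{A Douglas-type model and the extension theorem}
We use Agler's interpolation theorem in the following form (see \cite[Chapter 11]{AMbook} and \cite{BT}). {\em Let $\lambda^1,\dots,\lambda^N\in\bD^m$ be distinct and let $w_1,\dots,w_N\in\bC$. Suppose that $k_i\mapsto\overline{w_i}k_i$ is a contraction whenever $k_1,\dots,k_N$ is a basis of a Hilbert space for which the $m$ operators $k_i\mapsto\overline{\lambda^i_j}k_i$ are contractions. Then there is $F\in H^\infty(\bD^m)$ of norm at most one with $F(\lambda^i)=w_i$ for all $i$.}

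\begin{thm}\label{T:extend}
Every bounded holomorphic function on $Y_a$ extends to $\bD^m$ with the same norm. The surface $Y_a$ is not biholomorphic to $\bD^2$.
\end{thm}

\begin{proof}
Let $f$ be holomorphic on $\Omega_a$ with $|f|\le1$, and take distinct points $(s_i,p_i)\in\Omega_a$, $1\le i\le N$. Let $k_1,\dots,k_N$ be a basis of a space $\cH$ as in Agler's theorem, for the nodes $\Phi(s_i,p_i)$. Define $S^*k_i=\overline{s_i}k_i$ and $P^*k_i=\overline{p_i}k_i$. Proposition \ref{P:fund} applies. Since $P^{*l}\to0$, the Douglas embedding
$$
\Pi\colon\cH\to H^2(\cD),\qquad(\Pi x)(\zeta)=D(I-\zeta P^*)^{-1}x,
$$
is an isometry. By \eqref{fund},
\begin{equation}\label{lift}
\Pi k_i=\frac{Dk_i}{1-\overline{p_i}\zeta},\qquad(G+p_iG^*)^*Dk_i=\overline{s_i}\,Dk_i .
\end{equation}
In other words, $(M_{G+\zeta G^*},M_\zeta)$ is a lift of $(S,P)$.

Fix $0<r<1$ and put $A(\zeta)=r(G+\zeta G^*)$. Each eigenvalue of $A(\zeta)$ equals $\beta+\overline\beta\zeta$, where $\beta=r\langle Gv,v\rangle\in K_a$ for a unit eigenvector $v$. The Riesz functional calculus therefore defines a holomorphic matrix function
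$$
\Theta(\zeta)=f(A(\zeta),\zeta),\qquad\zeta\in\bD .
$$

We check that $\|\Theta\|\le1$. Off a finite set $E\subset\bC$, the eigenvalues of $A(\zeta)$, its spectral idempotents and its nilpotent parts are holomorphic branches of algebraic functions \cite[\S II.1]{Kato}. For $\zeta\in\bT$ we have $A(\zeta)=\zeta A(\zeta)^*$, so $A(\zeta)$ is normal. Hence the nilpotent parts vanish identically, and the idempotents are orthogonal projections on $\bT\setminus E$. It follows that $\limsup\|\Theta\|\le1$ at each point of $\bT\setminus E$. It also follows that $u\Theta$ is bounded for some polynomial $u$ with zeros only in $E\cap\bT$. As $u$ is outer, $\|\Theta\|\le1$ on $\bD$.

By \eqref{lift}, $M_\Theta^*\Pi k_i=\overline{f(rs_i,p_i)}\,\Pi k_i$. Letting $r\to1$, we see that $k_i\mapsto\overline{f(s_i,p_i)}k_i$ is a contraction. Agler's theorem gives a function in the unit ball of $H^\infty(\bD^m)$ which agrees with $f\circ\Phi^{-1}$ at the nodes. A normal families argument, with the nodes increasing to a dense subset of $Y_a$, gives the extension.

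Consequently the Carath\'eodory norm of $\Omega_a$ at the origin is $\max_j|p+\overline{a_j}s|$. Its directional derivative at $(0,1)$ in the direction $(s,0)$ is $\max_j\re(\overline{a_j}s)$. This is not a maximum of two real-linear functions, as it would be for the bidisk.
\end{proof}

\section{Rulings: existence and rigidity}\label{S:rulings}

We now recover the lines of a polygonal surface from the extension property.

\begin{definition}\label{D:ruling}
A \textbf{ruling} of a complex submanifold of a polydisk is a real-analytic field $\eta$ of unit tangent vectors on a nonempty open subset such that:
\begin{enumerate}
\item[(i)] the active set $J$ of $\eta$ is constant, and $z_J$ has constant rank two;
\item[(ii)] at each point there is a tangent vector $x$ for which the complex numbers $x_j/\eta_j$, $j\in J$, are not collinear.
\end{enumerate}
The convex hull of these numbers is the \textbf{polygon} of the ruling at that point. By (i) it is determined up to a complex affine map. A \textbf{corner} for $(\eta,J)$ is a tangent vector $\xi$ such that the numbers $\xi_j/\eta_j$, $j\in J$, lie in $\overline\bD$ and include three distinct points of $\bT$.
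\end{definition}

Call a closed disk a \textbf{supporting disk} of a polygon if it contains the polygon and has at least three vertices on its boundary. Each supporting disk gives a corner. For each edge there is a supporting disk whose boundary passes through both endpoints: start with the half-plane, and move through the disks with this chord until a third vertex is reached.

\subsection{Ruled surfaces are polygonal}
The dimension count in the next proof is the classical one of Siegel and Andreotti. The rigidity of three fibrations near a rational curve of self-intersection one also appears in work of Falla Luza and Loray \cite{FL}.

\begin{lemma}\label{L:flat}
Let $W\subset\bD^m$ be a smooth complex surface through $0$, not necessarily closed, with a ruling $\eta$ such that $\eta(0)=(1,\dots,1)$. Suppose that, for each $\lambda\in W$ near $0$, the disk through $\lambda$ with tangent $\eta(\lambda)$ whose components are automorphisms of $\bD$ lies in $W$ near $\lambda$. Then there are coordinates $(s,p)$ on $W$ centered at $0$, and non-collinear $a_1,\dots,a_m\in\bC$, such that $z_j=\Phi_{a_j}(s,p)$ near $0$.
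\end{lemma}

\begin{proof}
Pass to the upper half-plane in each variable, with base point $(i,\dots,i)$. Parametrize the curve $W\cap\{z_1=i\}$ real-analytically by $u\in\bR^2$ near $0$. The disks through its points have the form
$$
\Psi(t,u)=(t,\varphi_2^u(t),\dots,\varphi_m^u(t)),
$$
where the $\varphi^u_j$ are real M\"obius maps equal to the identity at $u=0$. Extend $\Psi$ holomorphically to $t\in\bP^1$ and small $u\in\bC^2$. It maps a neighborhood of $(i,0)$ into $W$, so its rank is at most two everywhere.

The derivatives $v_j,w_j$ of the components of $\Psi$ with respect to $u_1,u_2$ at $u=0$ are real quadratics in $t$, which we regard as binary forms. We have $v_1=w_1=0$, and the bound on the rank gives $v_jw_k=v_kw_j$. Thus
$$
(v_j,w_j)=L_j\cdot(\theta_1,\theta_2)
$$
with real forms $L_j$ and coprime real forms $\theta_1,\theta_2$. The $\theta$'s are not constant, since the vectors $v(i)$ and $w(i)$ are independent over $\bR$. The $L_j$ are not all proportional, by Definition \ref{D:ruling}(ii). So all these forms are linear, and the $L_j$ have no common zero. Hence $\Psi$ has rank exactly two near $\bP^1\times\{0\}$. By the rank theorem its image there is a connected smooth surface $U\subset(\bP^1)^m$ containing the diagonal $C\cong\bP^1$. The normal bundle of $C$ in $U$ is the quotient of $\cO^2$ by the kernel of $(\theta_1,\theta_2)$, which is $\cO(1)$.

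Filter sections over $U$ by their order of vanishing along $C$. For a line bundle of degree $e\ge0$ on $C$, the successive quotients embed in $H^0(\bP^1,\cO(e-k))$, $k\ge0$. So its space of sections has dimension at most $(e+1)(e+2)/2$. The Hilbert function of the Zariski closure of $U$ therefore grows at most quadratically, and this closure is an irreducible projective surface. The inclusion of $U$ lifts to an open embedding into the normalization. After resolving the singularities, we may regard $U$ as an open subset of a smooth projective surface $X$.

The same filtration shows that $U$ has no nonzero holomorphic $1$-form, since $\Omega^1_U|_C$ is an extension of $\cO(-2)$ by $\cO(-1)$. By Hodge symmetry, $H^1(X,\cO_X)=0$. The exact sequence
$$
0\to\cO_X\to\cO_X(C)\to\cO_C(1)\to0
$$
now shows that $\cO_X(C)$ has three independent sections and no base point. The resulting morphism $X\to\bP^2$ has degree $C\cdot C=1$, and it maps a neighborhood of $C$ isomorphically onto a neighborhood of a line. Each $z_j$ becomes a rational function on $\bP^2$ which has no indeterminacy on that line and has degree one there. It is therefore a quotient of linear forms.

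Choose affine coordinates $(\sigma,t)$ in which the line is $\sigma=0$ and $z_1=t$. Then $z_j=(t+b_j\sigma)/(1+c_j\sigma)$. The normal derivative $(b_j-c_jt)_j$ is proportional to $(L_j(t))_j$, and the factor is constant because the $L_j$ have no common zero. After rescaling $\sigma$, all $b_j$ and $c_j$ are real. Finally,
$$
\frac{z_j-i}{z_j+i}=\Phi_{a_j}\Big(\frac{\sigma}{t+i},\frac{t-i}{t+i}\Big),\qquad a_j=b_j+ic_j .
$$
The $a_j$ are not collinear, by Definition \ref{D:ruling}(ii).
\end{proof}

By Theorem \ref{T:smooth}(2), the lemma applies, after normalization, to the local image under $z_J$ of an extension set at each point of any ruling.

\subsection{Existence of a ruling}

\begin{proposition}\label{P:exist}
An extension set $V$ which is not a retract has a ruling.
\end{proposition}

\begin{proof}
{\em Step 1: a hypersurface of unit vectors.} Call $B$ a basis at $\lambda$ if $z_B$ is a coordinate system on $V$ at $\lambda$. Then $\xi_k=\sum_{j\in B}c_{kj}\xi_j$ on $T_\lambda V$. Call $k$ {\em large} for $B$ if $\sum_j|c_{kj}|>1$. These are open conditions, so there is a connected open set $U\subset V$ on which the bases and their large indices do not change. By Theorem \ref{T:smooth}(3), each basis has a large index.

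Fix $\lambda\in U$. For each basis $B$ and each large $k$, the expression
$$
\Big(\xi_k\sum_{j\in B}\overline{c_{kj}}\,\xi_j^{-1}-1\Big)\prod_{j\in B}\xi_j
$$
is a nonzero homogeneous polynomial on $T_\lambda V$. By Lemma \ref{L:max} there is a full vector at which none of these vanishes. Fix a basis $B$ in its active set. Let $\cT\cong U\times\bT^B$ be the set of tangent vectors with $|\xi_j|=1$ for $j\in B$, and let $\cT_0\subset\cT$ be the set where $|\xi_k|<1$ for all large $k$. The fiber over $\lambda$ meets both $\cT_0$ and the complement of its closure.

Call $\xi\in\cT$ {\em bad} if, for some large $k$, we have $|\xi_k|=1$ and $\xi$ is a critical point of $|\xi_k|$ on its fiber. Criticality means that all the numbers $c_{kj}\xi_j/\xi_k$ are real. Consider the fiber over $\lambda$. If at most two of the $c_{kj}$ are nonzero, then the critical values of $|\xi_k|$ are its maximum and minimum, and neither equals one. Otherwise the critical points lie in finitely many cosets of subtori of codimension two. So the bad points do not disconnect this fiber, and $\partial\cT_0$ has points which are not bad.

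Among all such points, choose $\eta$ for which the set $L\neq\emptyset$ of active large indices is as small as possible. In a small ball about $\eta$, the equations $|\xi_k|=1$, $k\in L$, define connected real-analytic hypersurfaces transverse to the fibers. They all coincide. Otherwise their intersection would not disconnect the ball, and a point of $\partial\cT_0$ outside it would contradict the choice of $\eta$. Call this hypersurface $\Sigma$. It consists of full unit vectors.

{\em Step 2: each $z_k$, $k\in L$, depends on only two of the variables $z_B$.} Normalize so that $B=\{1,\dots,d\}$, the base point of $\eta$ is $0$, and $\eta_j=1$ for $j\in B\cup\{k\}$. Write $z_k=f(z_1,\dots,z_d)$. The coefficients $c_{kj}$ have sum one and are not all real; say $c_{k1}\notin\bR$.

For automorphisms $\varphi_2,\dots,\varphi_d$ of $\bD$ near the identity, consider the surface in $V$ given by $z_B=(z_1,\varphi_2(t),\dots,\varphi_d(t))$. Since $c_{k1}\notin\bR$, the implicit function theorem provides a real-analytic tangent field on this surface with values in $\Sigma$. Its geodesics stay in the surface locally. Thus Lemma \ref{L:flat} applies to the image of the surface under $(z_1,z_2,z_k)$. It follows that, for fixed $z_1$, the function
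$$
\psi(t)=f(z_1,\varphi_2(t),\dots,\varphi_d(t))
$$
is linear fractional, so that $2\psi'(0)\psi'''(0)=3\psi''(0)^2$.

As $\operatorname{Aut}\bD$ is a real form of the M\"obius group, this identity persists for all complex M\"obius maps $\varphi_j$ near the identity. Take $\varphi_j(t)=z_j+t/(1-\sigma_jt)$ and write $f_j=\partial f/\partial z_j$. The terms which are quadratic in $\sigma$ give
$$
\Big(\sum_{j\ge2}f_j\Big)\Big(\sum_{j\ge2}f_j\sigma_j^2\Big)=\Big(\sum_{j\ge2}f_j\sigma_j\Big)^2 .
$$
Hence $f_if_j=0$ for $2\le i<j$. After relabeling, $f$ depends only on $z_1$ and $z_2$. The fiber of $\Sigma$ is then given near $\eta$ by $\xi_1=\xi_2$, so the pair $\{1,2\}$ is the same for every $k\in L$.

{\em Step 3: the ruling.} Extend $\eta$ to a local real-analytic section of $\Sigma$. Let $J_0\supset\{1,2\}\cup L$ consist of the indices $l$ for which $z_l$ is locally a function of $z_1,z_2$. After moving the base point slightly, each $l\notin J_0$ has $c_{lj}\ne0$ for some $j\ge3$.

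Multiply $\eta_3,\dots,\eta_d$ by $1-\varepsilon$ for a small $\varepsilon>0$. The components indexed by $J_0$ do not change. Near the base point every $l\notin J_0$ is now inactive: a large $l$ was inactive already, and otherwise $|\eta_l|<\sum_j|c_{lj}|\le1$. Restrict to an open set on which the active set is constant. This set lies in $J_0$ and contains $1,2,k$. Since $1,0,c_{k1}$ were not collinear in Step 2, we have a ruling.
\end{proof}

\subsection{Corners}
So far we have used the extension property only for data at two points or for first derivatives. The next result uses second derivatives.

\begin{thm}\label{T:corner}
Let $\eta$ be a ruling of an extension set $V$, with active set $J$. Then every corner $\xi$ for $(\eta,J)$ satisfies $\|\xi\|=1$.
\end{thm}

\begin{corollary}\label{C:dim}
An extension set which is not a retract has dimension two.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{C:dim}]
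By Proposition \ref{P:exist} there is a ruling, and hence a corner. Adding any element of $\ker dz_J$ gives another corner. By Theorem \ref{T:corner}, this kernel must be zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:corner}]
We may multiply $\xi$ by a unimodular constant. By Lemma \ref{L:flat} and Remark \ref{R:normalize}, we may then assume that the point is $0$, that $s,p$ are part of a coordinate system on $V$ centered there, and that
$$
z_j=\Phi_{a_j}(s,p)\quad(j\in J),\qquad(ds,dp)(\eta)=(0,1),\qquad(ds,dp)(\xi)=(1,0).
$$
Thus $\xi_j=\overline{a_j}$ and $|a_j|\le1$ for $j\in J$, and we may suppose that $a_1,a_2,a_3$ are distinct and unimodular. Since $V$ is connected, the identity
\begin{equation}\label{rel1}
\det\,[\,z_j,\ 1,\ a_jz_j-\overline{a_j}\,]_{j=1}^3=0
\end{equation}
holds on $V$, and hence on the space $\fM$ from the proof of Lemma \ref{L:isolated}.

For small $\delta>0$, let $g$ be the curve in $V$ given in our coordinates by $g(t)=i\delta t\,\xi+(1-2\delta^2)t^2\eta$. Modulo $t^3$,
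\begin{align*}
z_j(g(t))&=i\delta\,\overline{a_j}\,t+(1-2\delta^2+\delta^2|a_j|^2)t^2&&(j\in J),\\
z_k(g(t))&=i\delta\,\xi_k\,t+(\eta_k+O(\delta^2))t^2&&(k\notin J).
\end{align*}
A polynomial $\alpha t+\alpha't^2$ is the $2$-jet of a self-map of $\bD$ exactly when $|\alpha'|\le1-|\alpha|^2$. Since $|\eta_k|<1$ for $k\notin J$, we can fix $\delta$ so small that $g$ has the same $2$-jet as a holomorphic map $h\colon\bD\to\bD^n$.

Let $\cP=\bC[t]/(t^3)$, with $1,t,t^2$ orthonormal and with the conjugation $\widetilde q(t)=t^2\overline{q(1/\overline t)}$. Put $r_j=1-i\delta a_jt$. Then $h_jr_j=\widetilde r_j$ in $\cP$ for $j=1,2,3$. For $f\in\cA$ define
$$
\cJ f=(f\circ g)\,r_1\in\cP,\qquad\ell(f)=\text{the coefficient of $t^2$ in }(f\circ g)\,r_1^2 .
$$
The map $\cJ$ is onto, since $h_1'(0)\neq0$, and
\begin{equation}\label{pairing}
\ell(ff')=\langle\cJ f,\widetilde{\cJ f'}\rangle\qquad(f,f'\in\cA).
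\end{equation}
With $F$ as in \eqref{EP}, $\ell(f)$ is the mean of $(F\circ h)\,r_1^2\,\overline t^{\,2}$ over $\bT$. Hence $|\ell(f)|\le(1+\delta^2)\|f\|_V$. As $\ell(z_1)=1+\delta^2$, there is a positive measure $\nu$ on $\fM$ such that $|z_1|=1$ almost everywhere and
$$
\ell(f)=\int f\,\overline{z_1}\,d\nu\qquad(f\in\cA).
$$

We next locate the support of $\nu$. By \eqref{pairing}, $\cJ$ extends boundedly to the closure $H^2(\nu)$ of $\cA$ in $L^2(\nu)$, and
$$
\langle f,1\rangle_\nu=\langle\cJ f,r_1\rangle,\qquad\langle f,z_1\rangle_\nu=\langle\cJ f,\widetilde r_1\rangle .
$$
Let $E\colon\cP\to H^2(\nu)\ominus\ker\cJ$ be the inverse of $\cJ$ on that subspace. Then $Er_1=1$ and $E\widetilde r_1=z_1$. The Hermitian form $\langle Eq,Eq'\rangle_\nu-\langle q,q'\rangle$ therefore descends to the one-dimensional quotient of $\cP$ by the span of $r_1$ and $\widetilde r_1$. The conjugation acts on this quotient, so $\|E\widetilde q\|=\|Eq\|$ for all $q$.

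For $j=1,2,3$, the projection of $z_jEr_j$ onto the range of $E$ is $E\widetilde r_j$. On the other hand, $\|z_jEr_j\|\le\|Er_j\|=\|E\widetilde r_j\|$. Hence $z_jEr_j=E\widetilde r_j$. With $x_l=Et^l$, this says that almost everywhere
\begin{equation}\label{rel2}
x_0z_j-x_2=i\delta x_1(a_jz_j+\overline{a_j})\qquad(j=1,2,3).
\end{equation}
Where $x_1=0$ we have $x_0=Er_1=1$, and so $z_1=z_2=z_3$.

Consider a point at which $z=(z_1,z_2,z_3)$ is not a constant vector. There \eqref{rel1} and \eqref{rel2} show that the vectors $(\overline{a_j})$ and $(a_jz_j)$ both lie in the span of $z$ and $(1,1,1)$. Thus $z_j=\alpha\overline{a_j}+\alpha'$ for some scalars $\alpha,\alpha'$, and $(a_jz_j)=(\alpha+\alpha'a_j)$ lies in the span of $(\overline{a_j})$ and $(1,1,1)$. Since the $a_j$ are not collinear, $\alpha'=0$.

We have shown that $z_2\overline{z_1}$ equals $1$ or $a_1\overline{a_2}$ almost everywhere. So $w=(z_2-z_1)/(a_1\overline{a_2}-1)$ satisfies $w\overline{z_1}\in\{0,1\}$ almost everywhere. Since $w\circ g=i\delta\,\overline{a_1}\,t$ in $\cP$, the functional
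$$
f\mapsto\ell(fw)=\delta^2\big(2f(0)-\overline{a_1}\,df(\xi)\big)
$$
is represented by a positive measure. Apply it to $f=(1+\omega z_k)/(1-\omega z_k)$ with $|\omega|<1$, which has positive real part. We get $\re(\overline{a_1}\omega\xi_k)\le1$ for all such $\omega$, and hence $|\xi_k|\le1$ for every $k$.
\end{proof}

\section{Extension sets: retracts and polygonal graphs}\label{S:class}

\begin{thm}\label{T:main}
For a nonempty set $V\subset\bD^n$ the following are equivalent:
\begin{itemize}
\item[(i)] $V$ is an extension set;
\item[(ii)] $V$ is a retract, or an automorphism of $\bD^n$ carries $V$ onto
$$
\{(y,\varphi(y))\colon y\in Y_a\},
$$
where $Y_a\subset\bD^m$ is a polygonal surface, $3\le m\le n$, and $\varphi\colon Y_a\to\bD^{n-m}$ is holomorphic.
\end{itemize}
The two alternatives in {\rm(ii)} exclude each other. In both cases every bounded holomorphic function on the manifold $V$ extends to $\bD^n$ with the same norm.
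\end{thm}

\begin{corollary}\label{C:tridisk}
The extension sets in $\bD^3$ are the retracts and the images of the surface $\cK$ in \eqref{K} under automorphisms.
\end{corollary}

Both proofs use the tangent field to the lines of $\Omega_a$,
$$
\eta=(1-|p|^2)(\partial_p+\overline\beta\partial_s).
$$
It is a ruling of $Y_a$ with all indices active. Differentiating \eqref{Phi}, and taking $x=(1-|p|^2)\partial_s$, we find that its polygon is the convex hull of the points
\begin{equation}\label{alpha}
\alpha_j:=\frac{x_j}{\eta_j}=\frac{\overline{a_j}-pa_j}{1+2\re(a_j\beta)} .
\end{equation}
This is a real projective image of the convex hull of the $a_j$. So the same indices give the vertices and the edges at every point. Up to a complex factor, the maps $b\mapsto\overline b-pb$ with $p\in\bD$ are all the orientation-reversing real-linear automorphisms of $\bC$.

\begin{proof}[Proof of Corollary \ref{C:tridisk}]
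By Theorem \ref{T:main}, it suffices to show that $Y_a$ is an automorphic image of $\cK$ when $m=3$. By \eqref{alpha} the triangle is equilateral at some point. Applying Lemma \ref{L:flat} there, and then Remark \ref{R:normalize}, we may assume that $a=(1,\omega,\omega^2)$ with $\omega=e^{2\pi i/3}$. In the variables $\overline{a_j}z_j$, equation \eqref{det} is \eqref{K}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Assume (ii). Bounded holomorphic functions extend with the same norm, either by composition with a retraction or by Theorem \ref{T:extend}. Moreover $V$ is a common zero set of bounded holomorphic functions. For a retract use $r(z)-z$. For a graph use the minors in \eqref{det} together with extensions of the components of $\varphi$. So (i) holds. The alternatives exclude each other by \cite{HS} and the last assertion of Theorem \ref{T:extend}.

Conversely, let $V$ be an extension set which is not a retract. It is a connected surface and has rulings. Choose a ruling and a point at which its polygon has the greatest possible number $N$ of vertices, and let $J$ be its active set. By Lemma \ref{L:flat}, Remark \ref{R:normalize} and the identity principle, we may assume that
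$$
z_J=\Phi\circ\pi\quad\text{for a holomorphic map }\pi\colon V\to\Omega_a ,
$$
and that the ruling is tangent to the line at the chosen point. We must show that $\pi$ is biholomorphic.

Let $V^\circ$ be the connected open set where $\pi$ is locally biholomorphic, and pull the fields $\eta$ and $x$ back to $V^\circ$. Put
$$
U=\{\lambda\in V^\circ\colon|\eta_k|<1\text{ for all }k\notin J\},
$$
and let $V'$ be the closure of $U$ in $V$. The set $U$ is open and nonempty, and $\eta$ is a ruling on it.

{\em Step 1: estimates on $V'$.} At a point of $U$, the vector $\eta$ and any corner form a basis of unit vectors, by Theorem \ref{T:corner}. Up to unimodular factors, this basis comes from one of finitely many continuous frames on $\Omega_a$, one for each triple of vertices. So there is a continuous function $C$ on $\Omega_a$ such that
\begin{equation}\label{cover}
\|v\|\le C(\pi(\lambda))\,|d\pi(v)|\qquad(v\in T_\lambda V)
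\end{equation}
for $\lambda\in U$, and hence for $\lambda\in V'$. In particular $V'\subset V^\circ$, and $\|\eta\|=1$ on $V'$.

Corners for $(\eta,J)$ have norm one at all points of $V'$. To see this, take a supporting disk at such a point, and consider the vertices on its boundary. At nearby points of $U$, take a supporting disk for the polygon spanned by those vertices alone. These disks converge to the given one, so they eventually support the whole polygon. Now pass to the limit in Theorem \ref{T:corner}.

{\em Step 2: lifting lines.} If $\lambda\in V^\circ$ and $\|\eta(\lambda)\|=1$, then the geodesic for $\eta(\lambda)$ is a lift to $V$ of the entire line through $\pi(\lambda)$. By Vitali's theorem these lifts depend continuously on $\lambda$. By the Schwarz--Pick lemma the active set is constant along each of them. So a lift through a point of $U$ lies in $U$ apart from a discrete set, and a lift through a point of $V'$ lies in $V'$.

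Let $\Gamma$ be the lift through a point $\lambda\in V'$. We shall prove in Steps 3 and 4 that
\begin{equation}\label{claim}
\|\eta\|=1\text{ on a neighborhood in $V$ of some point }\mu\in\Gamma .
\end{equation}
Granting this, the neighborhood lies in $V'$, because for $k\notin J$ the real-analytic function $|\eta_k|^2$ is not identically one on $V^\circ$. The lifts through this neighborhood lie in $V'$ and fill a neighborhood of $\lambda$. Thus $V'$ is open and closed, and $V'=V$. Since $V$ is closed in $\bD^n$, inequality \eqref{cover} now shows that smooth paths lift under the local biholomorphism $\pi$. So $\pi$ is a covering of the simply connected domain $\Omega_a$, and it is biholomorphic.

{\em Step 3: a second ruling.} A triangle is the intersection of the closed elliptical regions whose boundaries pass through its vertices. In view of \eqref{alpha}, this has the following consequence:
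\begin{equation}\label{ellipse}
\begin{gathered}
\text{given four distinct vertices, there is a point of $\Gamma$ at which}\\
\text{the fourth lies strictly outside the circle through the first three.}
\end{gathered}
\end{equation}
Cross-ratios of vertices are holomorphic along $\Gamma$. So we can choose $\mu\in\Gamma$ at which no four vertices are concyclic. Take a supporting disk at $\mu$, say through $\alpha_1,\alpha_2,\alpha_3$. The disk through these three vertices is supporting near $\mu$ too. Let $\xi$ be a real-analytic field of corresponding corners.

By Step 1, $\|\xi\|=1$ on $\Gamma$ near $\mu$. In the chart $(z_1,z_2)$, the geodesics for these vectors depend smoothly on the initial point and are transverse to $\Gamma$. So they fill a connected neighborhood $O$ of $\mu$. If $O$ is small, their unit tangent vectors are independent of $\eta$, and the indices $1,2,3$ are active for them. They are therefore unimodular multiples of $\xi$. Hence $\|\xi\|=1$ on $O$.

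Let $J'$ be the set of $k$ with $|\xi_k|\equiv1$ on $O$. On a dense open subset of $O$, the field $\xi$ is a ruling with active set $J'$. Suppose that $|\eta_k|\le1$ near $\mu$ for every $k\in J'$. Then $\eta$ is a corner for $(\xi,J')$ near $\mu$, and Theorem \ref{T:corner} gives \eqref{claim}.

{\em Step 4: the remaining case does not occur.} Suppose instead that some $k\in J'$ has $|\eta_k|>1$ at points arbitrarily near $\mu$. Then $|\eta_k|=1$ at $\mu$, and hence along $\Gamma$. The function $\alpha_k=x_k/\eta_k$ is holomorphic on $\Gamma$. By Step 1, at every point of $\Gamma$ it lies in every supporting disk. Since $k\in J'$, it lies on the circle through $\alpha_1,\alpha_2,\alpha_3$ near $\mu$. Its cross-ratio with these three points is thus real near $\mu$, and so is constant on $\Gamma$.

If $\alpha_k=\alpha_1$ on $\Gamma$, then $z_k$ agrees to first order along $\Gamma$ with an automorphism of $\bD$ applied to $z_1$. Both functions are automorphisms on the geodesics of Step 3, so they agree on $O$. Then $|\eta_k|\equiv1$, contrary to assumption. The same applies to $\alpha_2$ and $\alpha_3$. After relabeling, therefore, at every point of $\Gamma$ the point $\alpha_k$ lies on the open arc from $\alpha_1$ to $\alpha_2$ which avoids $\alpha_3$.

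At $\mu$, the numbers $\eta_j/\xi_j$, $j\in J'$, lie in $\overline\bD$ and include four distinct points of $\bT$. So the polygon of the ruling $\xi$ has at least four vertices near $\mu$. By maximality, $N\ge4$.

On the other hand, consider at any point of $\Gamma$ a supporting disk with $\alpha_1$ and $\alpha_2$ on its boundary. It contains $\alpha_3$ and $\alpha_k$, which lie on opposite arcs, so it must be the disk through $\alpha_1,\alpha_2,\alpha_3$. It follows that $[\alpha_1,\alpha_2]$ is an edge. Indeed, suppose that at $\mu$ there were a vertex on the side of this chord opposite to $\alpha_3$. Enlarging the disk on the side of $\alpha_3$, with the chord fixed, would then produce a second such supporting disk.

Every edge is a chord of a supporting disk. Hence the disk through $\alpha_1,\alpha_2,\alpha_3$ contains the polygon at every point of $\Gamma$. As $N\ge4$, this contradicts \eqref{ellipse}. This proves \eqref{claim} and completes the proof of Theorem \ref{T:main}.
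\end{proof}

\noindent
\textbf{Epilogue.} Products of retracts are retracts, but products of extension sets need not be extension sets. The set $\cK\times\bD\subset\bD^4$ has dimension three and is not a retract. By Corollary \ref{C:dim}, some polynomial therefore has no norm-preserving extension from it, although every bounded holomorphic function on $\cK$ has one. Thus the extensions furnished by Theorem \ref{T:extend} cannot in general be chosen to depend holomorphically on a parameter while respecting a common bound.

\end{document}
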